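\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\K}{{\mathcal K}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\bv}{{\bf v}}
\newcommand{\oO}{\overline\Omega}
\newcommand{\Op}{{\rm Op}}
\newcommand{\LIM}{\mathop{\rm LIM}}
\newcommand{\pf}{\noindent{\em Proof:} }
\newcommand{\qed}{\hfill$\Box$\medskip}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\begin{document}
\title{Maxwell's Equations without Scalar Impedance:\\ Generic Stability of the Inverse Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract:} We study the dynamical inverse boundary value problem for Maxwell's equations in smooth media of arbitrary anisotropy, whose characteristics may change multiplicity in any way. The rays are assumed to escape and not to cross themselves. Near every such medium, the admittance map on a finite time interval determines the permittivity tensor with Lipschitz stability, up to a finite dimensional space. The main result is that this space is trivial for an open and dense set of media. The same holds within the class of smooth bodies placed in a vacuum.

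\section*{Introduction}

When the permittivity $\epsilon$ and the permeability $\mu$ are not proportional, the two polarizations of an electromagnetic wave have different speeds. Such media are called birefringent. Every non-magnetic crystal with an anisotropic permittivity is an example. Sylvester \cite{Sy} conjectured that boundary measurements determine an anisotropic medium up to a change of coordinates.

Kurylev, Lassas and Somersalo \cite{KLS1,KLS2} proved this for media with scalar impedance, $\mu=\alpha^2\epsilon$. They used the boundary control method, which depends on having a single wave speed. The fixed frequency results of \cite{OPS,KSU} also concern proportional tensors. For birefringent media there are results on boundary determination \cite{HT} and on the Born approximation \cite{AS}; see \cite{LMOSZ} for a linearized elastic analogue. The recently announced solution of the anisotropic Calder\'on problem \cite{OAI} applies to the static limit of the data. It gives $\epsilon$ and $\mu$ up to two unrelated diffeomorphisms, and it does not give the position of one tensor relative to the other.

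Our model is the theorem of Stefanov and Uhlmann \cite{SU1,SU2} on the stable determination of generic simple metrics. They show that the linearized problem, a geodesic ray transform, is elliptic, and that it is injective for real analytic metrics. Both steps need a replacement here. The Fresnel surface has conical points, so there is no smooth ray flow. Moreover, where a smooth body meets the vacuum, the two speeds merge to infinite order.

The proof rests on two ideas. The first is to use backscattered waves. It is known that linearized reflection leads to pseudodifferential operators when the multiplicities are constant \cite{Be,SdH}. We show that this remains true for any multiplicity. All that is needed is that two waves leaving a point in opposite directions stay apart.

The second idea gives injectivity without analyticity. As in Uhlenbeck's work on generic spectra \cite{Uh}, we suppose that a degeneracy survives all small perturbations, and we differentiate. We take the perturbations to be scatterers of the size of a wavelength. An invisible change of the medium then produces a phase shift which is conserved in each reflection, that is, a collision invariant in the sense of kinetic theory \cite{Sp}. Such invariants are linear in the wave vector and the frequency, and this forces the change to vanish.

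For media satisfying the ray condition of Definition \ref{def rays}, the results are as follows.
\begin{enumerate}
\item Near every medium, and for a given permeability, the admittance map on a finite time interval and finitely many moments determine the permittivity with Lipschitz stability (Theorem \ref{thm stab}).
\item For an open and dense set of media no moments are needed. Density holds even if the medium is kept fixed outside the domain (Theorem \ref{thm gen}).
\item Near the media of this set, if the domain is a ball, the data for all times determine both tensors up to one diffeomorphism (Corollary \ref{cor both}). This is the only place where \cite{OAI} is used.
\end{enumerate}
Neither the birefringence nor the inhomogeneity is assumed to be small. We do not settle Sylvester's conjecture for all smooth media: our uniqueness is local in the space of media, and it requires the ray condition.

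\section{Waves in a birefringent medium}

In this chapter we define rays, linearize the admittance map, and construct the waves used later.

Let $\Omega\subset\R^3$ be a bounded connected domain with smooth boundary. A {\em medium} is a pair $m=(\epsilon,\mu)$ of smooth, real symmetric, positive definite matrix functions on $\R^3$. We assume that all media have the same constant value outside a large fixed ball, and we use the $C^\infty$ topology. We identify $m$ with ${\rm diag}(\epsilon,\mu)$. Maxwell's equations for $u=(E,H)$ are
\begin{equation}\label{max}
Lu:=m\p_tu+i\cC(D)u=0,\qquad \cC(\xi)(E,H)=(-\xi\times H,\ \xi\times E),
\end{equation}
where $D=-i\nabla$. The operator $P=m^{-1}\cC(D)$ is self-adjoint in $L^2(m\,dx)$, and we put $S(t)=e^{-itP}$. The brackets $\langle\cdot,\cdot\rangle$ denote the Hermitian product of $L^2(dx)$, while the dot product is bilinear. We write $\Op$ for semiclassical quantization with parameter $h$, and use the standard calculus \cite{DS,Zw}.

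For $\xi\neq0$ the matrix $m^{-1}\cC(\xi)$ has two positive eigenvalues $\omega_1\le\omega_2$, both comparable to $|\xi|$. The others are $-\omega_1,-\omega_2,0,0$. An eigenvector $p=(E,H)$ for $\omega_j$ is called an {\em amplitude}. We take it real, with $mp\cdot p=1$, and then $\epsilon E\cdot E=\mu H\cdot H=1/2$.

If $\epsilon(x)$ and $\mu(x)$ are proportional, then $\omega_1=\omega_2$. Otherwise the point $x$ is {\em birefringent}, and $\omega_1<\omega_2$ outside at most two lines, the optic axes. In that case we call $\xi$ {\em simple}. Where the multiplicity is constant, $\omega_j$ is real analytic in $\xi$. We denote its eigenprojection by $\Pi_j$, and its group velocity by $\bv_j=\nabla_\xi\omega_j=2E\times H$.

\subsection{Rays}

Let $a(x,\xi)=m^{-1/2}\cC(\xi)m^{-1/2}$. A {\em ray} is a Lipschitz curve $(x(t),\xi(t))$ along which a fixed number $\omega>0$ is an eigenvalue of $a$, and for which, almost everywhere,
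\[
(\dot x,\dot\xi)\in{\rm conv}\big\{(\p_\xi a\,e\cdot\bar e,\ -\p_xa\,e\cdot\bar e):\ ae=\omega e,\ |e|=1\big\}.
\]
Where the multiplicity is constant, these are the rays of geometric optics. Elsewhere they may branch, as in conical refraction. The right side is convex, compact and upper semicontinuous. Hence a uniform limit of rays of media $m_n\to m$ is a ray of $m$ \cite[Sec.~1.4]{AC}.

\begin{definition}\label{def rays}
A medium satisfies the {\em ray condition} with time $T_0$ if each ray with $x(0)\in\oO$ has the following properties.
\begin{enumerate}
\item[i.] $x(\pm T_0)\notin\oO$.
\item[ii.] If $0<|t|\le T_0$ and $x(t)\in\oO$, then $x(t)\ne x(0)$. Also $x(t)\neq x'(t)$ for every ray starting from $(x(0),-\xi(0))$.
\end{enumerate}
\end{definition}

{\bf Remark 1.} For scalar impedance the rays are the geodesics of the travel time metric. The condition then holds if geodesics escape and have no self-intersections. Conjugate points are not excluded. Every homogeneous medium satisfies the condition, since $\xi\cdot\dot x=\omega$ along any ray.
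\medskip

For a unit vector $\eta$, let $\Gamma_\eta=\{\xi:\ |\xi/|\xi|-\eta|<\theta\}$.

\begin{lemma}\label{lem sep}
Let $m_0$ satisfy the ray condition. There are $c,\theta>0$ and a bounded open set $\Omega_1\supset\oO$ such that the following holds for all media near $m_0$ and all $\eta$. If $x$ and $x'$ are rays starting at $y\in\oO_1$ with covectors in $\Gamma_\eta$ and $\Gamma_{-\eta}$, then
\begin{enumerate}
\item[a.] $\eta\cdot\dot x\ge2c$ for $|t|\le c$;
\item[b.] $x(t)\notin\oO_1$ when $|t|$ is within $c$ of $T_0$;
\item[c.] $|x(t)-y|\ge2c|t|$ and $|x(t)-x'(t)|\ge2c|t|$, if $|t|\le T_0$ and $x(t)\in\oO_1$.
\end{enumerate}
In particular, the ray condition is open.
\end{lemma}

\pf We have $\xi\cdot\dot x=\omega$, $|\dot x|\le C$ and $|\dot\xi|\le C|\xi|$. This gives (a), and also (c) for small $t$. If the remaining claims failed for arbitrarily small constants and neighborhoods, a limit of rays with $|\xi(0)|=1$ would violate Definition \ref{def rays}. \qed

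The next result is a uniform semiclassical version of the propagation theorem of Ivrii \cite{Iv} and Wakabayashi \cite{Wa}. It is proved in the Appendix.

\begin{proposition}\label{prop prop}
Let $m_n$ be uniformly positive, with uniformly bounded derivatives of each order, and let $m_n\to m$ in $C^\infty_{loc}$. Let $h_n\to0$, $y_n\to y$, $t_n\to t$, $\chi\in C_0^\infty(]0,\infty[)$ and $\widehat\phi\in C_0^\infty(\R^3\setminus0)$. Suppose that no ray of $m$ starting from $\{y\}\times{\rm supp}\,\widehat\phi$ is over $x$ at time $t$. Then
\[
S_n(t_n)\chi(h_nP_n)\,\phi\big((\cdot-y_n)/h_n\big)=O(h_n^\infty)
\]
near $x$, together with all derivatives.
\end{proposition}

\subsection{The admittance map and its linearization}

Fix $T>T_0$. The {\em admittance map} $\cZ_m$ takes $\nu\times E$ to $\nu\times H$ on $\p\Omega\times[-T,T]$. Here $(E,H)$ solves (\ref{max}) in $\Omega$ and vanishes for $t$ near $-T$. We denote by $d(m_1,m_2)$ the norm of $\cZ_{m_1}-\cZ_{m_2}$ from $C^2$ to $L^2([-T,T];H^{-1/2}(\p\Omega))$. It is finite by the energy estimate.

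A field $u\in C^\infty([-T,T];H^\infty(\R^3))$ is {\em incoming} if $Lu=0$ near $\oO\times[-T,T]$ and $u=0$ near $\oO\times\{-T\}$. It is {\em outgoing} if the same holds with $\oO\times\{T\}$. We put $\|u\|_*=\max_{j+k\le4}\sup_t\|\p_t^ju\|_{H^k}$.

An incoming field can be {\em transferred} to another medium $m'$ by solving $L'u'=Lu$, $u'(-T)=u(-T)$. The field $u'$ is incoming for $m'$ and depends smoothly on $m'$. Outgoing fields are transferred in the same way from $t=T$.

Throughout, $f$ is a symmetric $3\times3$ matrix of distributions supported in $\oO$. It acts on fields by $f(E,H)=(fE,0)$. For $u$ incoming and $v$ outgoing we define
\[
I(f;u,v)=\int_{-T}^T\langle f\p_tu,v\rangle\,dt,\qquad
[f]_m=\sup_{\|u\|_*,\|v\|_*\le1}|I(f;u,v)|.
\]
The kernel of the linearized problem is $\K_m=\{f:\ [f]_m=0\}$.

\begin{lemma}\label{lem lin}
Let $\mu_1=\mu_2$ in $\Omega$, and let $f$ be the extension by zero of $(\epsilon_2-\epsilon_1)|_\Omega$. Then, locally uniformly in the media,
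\[
[f]_{m_1}\le C\big(d(m_1,m_2)+\|f\|_{L^\infty}^2\big).
\]
\end{lemma}

\pf Let $u$ be incoming and $v$ outgoing for $m_1$, both of norm one. Let $u+w$ be the solution in $\Omega$ for the medium $m_2$ that has the same data $\nu\times E$ as $u$. Then $L_2w=-f\p_tu$, with zero initial and boundary values. The energy estimate for $\p_tw$ gives $\|\p_tw\|_{L^2}\le C\|f\|_{L^\infty}$.

We also have $L_1w=-f\p_t(u+w)$. Pair this with $v$ over $\Omega\times[-T,T]$ and integrate by parts. The left side becomes the boundary pairing of $(\cZ_{m_2}-\cZ_{m_1})(\nu\times E)$ with the electric part of $v$, and the claim follows. \qed

\subsection{Probing waves}

From now on $m_0$ satisfies the ray condition and $m$ is close to $m_0$. The estimates below are uniform along any sequence $m_n\to m_0$ with large $n$. Therefore each single estimate is uniform in some neighborhood of $m_0$.

A {\em probe} is a pair of $\mathbb C^6$-valued functions $\phi,\phi'$ with $\widehat\phi\in C_0^\infty(\Gamma_\eta)$ and $\widehat\phi'\in C_0^\infty(\Gamma_{-\eta})$ for some $\eta$. Choose $\chi\in C_0^\infty(]0,\infty[)$ equal to one near all the values $\omega_j(x,\xi)$ with $\xi$ in these supports. For $y\in\Omega_1$ and $0<h\le1$, set
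\[
u^y(t)=S(t)\chi(hP)\phi\big((\cdot-y)/h\big),\qquad U(s,r)=u^y(hs,y+hr).
\]
Define $v^y$ and $V$ in the same way from $\phi'$. The field $U$ equals $S(s)\chi(P)\phi$ for the medium $m(y+h\,\cdot)$. This makes sense also for $h=0$, and we then call $U$ {\em frozen}.

\begin{lemma}\label{lem probe}
Let $y$ and $y+hr$ lie in a compact subset of $\Omega_1$, and let $|hs|\le T_0$. For every $M$,
\begin{align}
|U|\,|V|&\le C_M(1+|s|+|r|)^{-M},\label{dec1}\\
|U|+|V|&\le C_M(1+|s|)^{-M}\quad\hbox{if }|r|\le c|s|.\label{dec2}
\end{align}
The same holds with $\p_sU$ or $\p_sV$ in place of $U$ or $V$. All $(y,r)$-derivatives of $\p_sU\otimes\overline V$ satisfy the bound (\ref{dec1}). Finally, $u^y$ and $v^y$ are $O(h^\infty)$ in $\Omega_1$ when $|t|$ is close to $T_0$.
\end{lemma}

\pf By div-curl estimates, the $H^k$ norm of a field is equivalent to
\[
\sum_{j\le k}\|P^ju\|_{L^2(m\,dx)}+\|{\rm div}\,\epsilon E\|_{H^{k-1}}+\|{\rm div}\,\mu H\|_{H^{k-1}},
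\]
and this quantity is conserved. We combine it with the finite speed of propagation, Duhamel's formula and $\chi(P)=(2\pi)^{-1}\int\widehat\chi(t)S(-t)dt$. It follows that $U(s,\cdot)$ is a Schwartz function depending smoothly on $y$, $h$ and $m$. Its seminorms, and those of its $y$-derivatives, grow at most polynomially in $s$. Moreover $U$ is bounded, and it is $O(|r|^{-\infty})$ for $|r|\ge C(1+|s|)$.

It remains to consider sequences with $|s|\to\infty$ and $r/|s|$ bounded. We rescale space and time by $\ell=h|s|$. Then $U$ and $V$ become the waves of Proposition \ref{prop prop} for the medium $m(y+\ell\,\cdot)$, with parameter $1/|s|$, at time $\pm1$. Pass to a subsequence along which $y$, $\ell$ and $r/|s|$ converge.

In the limit medium, the two families of rays do not both reach the point $\lim r/|s|$. Neither of them reaches it if $|r|\le c|s|$. This is Lemma \ref{lem sep}(c) when $\lim\ell>0$, and it follows from (a) when $\lim\ell=0$. Proposition \ref{prop prop} now gives (\ref{dec1}) and (\ref{dec2}).

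A derivative in $s$ only changes $\chi$. Derivatives in $(y,r)$ are estimated by interpolation between (\ref{dec1}) and the polynomial bounds. The last claim follows from Lemma \ref{lem sep}(b). \qed

We make $u^y$ incoming as follows. Subtract the solution whose data at $t=-T_0$ is $u^y(-T_0)$ times a cutoff near $\oO$. The result vanishes near $\oO$ for $t$ close to $-T_0$, so it can be cut off in time there. This gives an incoming field $\tilde u^y$. It vanishes near $\oO$ for $t\le-T_0$, and it equals $u^y+O(h^\infty)$ for $t\ge-T_0$. Similarly we get an outgoing field $\tilde v^y$. Both have norm $\|\cdot\|_*$ at most $Ch^{-4}$.

\section{The inverse problem}

The goal of this chapter is to prove the following two theorems.

\begin{theorem}\label{thm stab}
Let $m_0$ satisfy the ray condition with time $T_0<T$. Then $\K_{m_0}$ is a finite dimensional space of smooth tensors. Let $\pi$ be the $L^2$-orthogonal projection onto it. There are $C$ and a neighborhood of $m_0$ such that any $m_1,m_2$ in it with $\mu_1=\mu_2$ in $\Omega$ satisfy
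\[
\|f\|_{H^{-12}(\R^3)}\le C\big(d(m_1,m_2)+\|\pi f\|_{L^2}\big),\qquad f=1_\Omega\,(\epsilon_2-\epsilon_1).
\]
\end{theorem}

\begin{theorem}\label{thm gen}
Among the media that satisfy the ray condition with time $T_0<T$, those with $\K_m=\{0\}$ form an open and dense set. More precisely, every neighborhood of a medium $(\epsilon,\mu)$ satisfying the condition contains a medium $m=(\epsilon+g,\mu)$ with ${\rm supp}\,g\subset\oO$ and $\K_m=\{0\}$.
\end{theorem}

{\bf Remark 2.} Suppose that $\K_{m_0}=\{0\}$, and let $k\ge0$ and $0<\sigma<1$. By interpolation,
\[
\|\epsilon_1-\epsilon_2\|_{C^k(\oO)}\le C\,d(m_1,m_2)^\sigma
\]
for media as in Theorem \ref{thm stab} that are bounded in a sufficiently high norm. By Theorem \ref{thm gen} this is the generic situation. It is also generic within the class of non-magnetic media that equal the vacuum outside $\Omega$ and satisfy the ray condition.

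\subsection{The backscattering operator}

Let $\psi\in C_0^\infty(\Omega_1)$ equal one near $\oO$. With each probe we associate the operator
\[
B_hf(y)=\psi(y)h^{-3}\int_{-T_0}^{T_0}\langle\psi f\p_tu^y,v^y\rangle\,dt .
\]
For $f$ supported in $\oO$ and any $M$,
\begin{equation}\label{BI}
B_hf(y)=\psi(y)h^{-3}I(f;\tilde u^y,\tilde v^y)+O(h^\infty)\|f\|_{H^{-M}}.
\end{equation}
In the rescaled variables, $B_h=\Op(q_h)$ with
\[
q_h(y,\zeta)F=\psi(y)\int_{|s|\le T_0/h}\int e^{ir\cdot\zeta}\psi(y+hr)\,F\p_sU\cdot\overline V\,dr\,ds .
\]
By Lemma \ref{lem probe}, the symbols $q_h$ are bounded in the Schwartz class. As $h\to0$ and $m\to m_0$, they converge to the symbol $q$ formed from the frozen waves of $m_0$. Thus $B_h$ is a pseudodifferential operator, whatever the multiplicities are.

Call a probe {\em regular} at $y$ if the eigenvalues have constant multiplicity on the supports of $\widehat\phi$ and $\widehat\phi'$. For such a probe, and where $\psi(y)=1$, the Fourier transform gives
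\begin{equation}\label{q}
q(y,\zeta)F=\frac{-i}{(2\pi)^2}\sum_{j,l}\int\delta\big(\omega_j(\xi)-\omega_l(\xi')\big)\,\omega_j(\xi)\,
F\Pi_j\widehat\phi(\xi)\cdot\overline{\Pi_l\widehat\phi'(\xi')}\,d\xi .
\end{equation}
Here $\xi'=\xi+\zeta$, and the sum is over the distinct positive eigenvalues. We call $\{\xi:\ \omega_j(\xi)=\omega_l(\xi+\zeta)\}$ a {\em resonance surface}. It is a regular analytic surface, because $\eta\cdot(\bv_j(\xi)-\bv_l(\xi'))>0$.

\begin{lemma}\label{lem ell}
Let $\psi(y)=1$ and $\zeta\neq0$. There are finitely many probes, regular at $y$, whose symbols $q^l(y,\zeta)$ have no common kernel among the complex symmetric matrices.
\end{lemma}

\pf Suppose that all regular probes annihilate $F$. Choose coordinates so that $\zeta=-|\zeta|e_3$, and take $\eta=e_3$.

For small $k\in\R^2$, let ${\mathcal S}_\pm(k)$ be the span of the amplitudes with frequency one and wave vector $(k,\xi_3)$, $\pm\xi_3>0$. The tangential components of such waves solve a $4\times4$ differential equation in $x_3$. The spaces ${\mathcal S}_\pm(k)$ correspond to its positive and negative spectral subspaces, so they are two-dimensional and continuous in $k$. At $k=0$, hence for small $k$, each of them is parametrized by the tangential part $H_\parallel$ of $H$.

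A pair of such wave vectors can be scaled so that $\xi'-\xi=\zeta$. In (\ref{q}), take $\widehat\phi$ and $\widehat\phi'$ to be amplitudes multiplied by narrow bump functions. This gives
\[
FE\cdot E'=0\qquad\hbox{for }(E,H)\in{\mathcal S}_+(k),\quad (E',H')\in{\mathcal S}_-(k).
\]
Finitely many $k$ have to be excluded because of the optic axes, but they are recovered by continuity.

At $k=0$, both $E$ and $E'$ fill the plane orthogonal to $n=\epsilon e_3$. Hence $F=b\otimes n+n\otimes b$ for some $b$. By (\ref{max}) we have $n\cdot E=-(k\times H)_3$, so that
\[
(k\times H)_3\,(b\cdot E')+(k\times H')_3\,(b\cdot E)=0 .
\]
Divide by $|k|$ and let $k\to0$ in all directions. We get $(b\cdot E')H_\parallel+(b\cdot E)H'_\parallel=0$ on ${\mathcal S}_+(0)\times{\mathcal S}_-(0)$. Choosing $H_\parallel$ and $H'_\parallel$ independent gives $b\cdot E=0$, so $b=\lambda n$. Then $\lambda(k\times H)_3(k\times H')_3=0$ for small $k\neq 0$, and thus $\lambda=0$. \qed

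\subsection{Stability}

We now prove Theorem \ref{thm stab}. Let $\beta\in C_0^\infty(\R^3\setminus0)$ generate a dyadic partition of unity. Let $\psi_0$ be a cutoff equal to one near $\oO$ and supported where $\psi=1$. By Lemma \ref{lem ell} and compactness, finitely many probes are jointly elliptic on the support of $\psi_0(y)\beta(\zeta)$. The parametrix construction gives, for small $h$,
\[
\psi_0\beta(hD)=\sum_l\Op(b_{l,h})B^l_h+O(h^\infty).
\]
Also $(1-\psi_0)\beta(hD)f=O(h^\infty)$ for $f$ supported in $\oO$. Hence (\ref{BI}) yields
\begin{equation}\label{dyad}
\|\beta(hD)f\|_{L^2}\le Ch^{-11}[f]_m+C_Mh^M\|f\|_{H^{-M}}\qquad\hbox{for every }M.
\end{equation}
In particular, the elements of $\K_{m_0}$ are smooth on $\R^3$. Summing over dyadic $h$, we get
\begin{equation}\label{fred}
\|f\|_{H^{-12}}\le C[f]_m+C\|f\|_{H^{-13}},
\end{equation}
uniformly for $m$ near $m_0$. By Rellich's theorem, $\dim\K_{m_0}<\infty$. We claim that, for $m$ near $m_0$,
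\begin{equation}\label{main est}
\|f\|_{H^{-12}}\le C\big([f]_m+\|\pi f\|_{L^2}\big).
\end{equation}
Otherwise there are $m_n\to m_0$ and $f_n$ with $\|f_n\|_{H^{-12}}=1$ and $[f_n]_{m_n}+\|\pi f_n\|\to0$. A subsequence converges in $H^{-13}$ to some $f$, and $f\neq0$ by (\ref{fred}). Transferring fields from $m_0$ to $m_n$, we see that $f\in\K_{m_0}$. This contradicts $\pi f=0$.

Finally, let $f=1_\Omega(\epsilon_2-\epsilon_1)$. Interpolation in $\Omega$ gives
\[
\|f\|_{L^\infty}\le C\|f\|_{H^{-12}}^{2/3}\|f\|_{H^{30}(\Omega)}^{1/3}.
\]
Combine this with (\ref{main est}) and Lemma \ref{lem lin}. The term $\|f\|_{L^\infty}^2\le C\|f\|_{H^{-12}}^{4/3}$ is absorbed if the neighborhood is small. This proves Theorem \ref{thm stab}. \qed

\subsection{Variation of the kernel}

By (\ref{main est}), $\pi$ is injective on $\K_m$ for $m$ near $m_0$. So $\dim\K_m$ is upper semicontinuous, which proves the openness in Theorem \ref{thm gen}.

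To prove density, consider the media $(\epsilon+g,\mu)$ with ${\rm supp}\,g\subset\oO$ that lie in a small open neighborhood of $(\epsilon,\mu)$. Choose one for which $\dim\K$ is minimal. The dimension is then constant near it, within this family.

We may assume in addition that every point of $\Omega$ is birefringent. Indeed, let $\rho$ be smooth, positive in $\Omega$ and zero outside. The image of the map $(x,\lambda)\mapsto(\lambda\mu-\epsilon-g)/\rho$ on $\Omega\times\R$ has measure zero in the six-dimensional space of symmetric matrices. It suffices to add $\rho G$ to $g$, with a small $G$ outside this image.

We denote the resulting medium by $m=(\epsilon,\mu)$ and use it as $m_0$. We fix $f\in\K_m$, and our aim is to show that $f=0$.

For $u$ incoming and $v$ outgoing, define the scattered waves $w^\mp$ by
\[
Lw^-=-f\p_tu,\quad w^-(-T)=0;\qquad Lw^+=-f\p_tv,\quad w^+(T)=0 .
\]

\begin{lemma}\label{lem var}
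For every real symmetric $g\in C_0^\infty(\Omega)$ there is $\dot f$, supported in $\oO$, with $\|\dot f\|_{H^{-12}}\le C\|g\|_{L^\infty}$ and
\begin{equation}\label{J}
-I(\dot f;u,v)=J(g;u,v):=\int_{-T}^T\big(\langle g\p_tu,w^+\rangle-\langle gw^-,\p_tv\rangle\big)dt
\end{equation}
for all incoming $u$ and outgoing $v$.
\end{lemma}

\pf Let $m_\lambda=(\epsilon+\lambda g,\mu)$. For small $\lambda$ the map $\pi:\K_{m_\lambda}\to\K_m$ is bijective, because the dimensions agree. Let $f_\lambda\in\K_{m_\lambda}$ satisfy $\pi f_\lambda=f$.

Transfer fields from $m_\lambda$ to $m$, and use the energy estimate and $f\in\K_m$. This gives $[f]_{m_\lambda}\le C|\lambda|\,\|g\|_{L^\infty}$. By (\ref{main est}), the quotient $(f_\lambda-f)/\lambda$ has norm at most $C\|g\|_{L^\infty}$ in $H^{-12}$. Let $\dot f$ be a weak limit as $\lambda\to0$.

Let $u_\lambda,v_\lambda$ be the transfers of $u,v$ to $m_\lambda$. Their derivatives at $\lambda=0$ satisfy $L\dot u=-g\p_tu$, $\dot u(-T)=0$, and $L\dot v=-g\p_tv$, $\dot v(T)=0$. From $I(f_\lambda;u_\lambda,v_\lambda)=0$ we obtain
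\[
-I(\dot f;u,v)=\int\big(\langle f\p_t\dot u,v\rangle+\langle f\p_tu,\dot v\rangle\big)dt
=\int\big(\langle\dot u,Lw^+\rangle-\langle Lw^-,\dot v\rangle\big)dt .
\]
Since $L$ is skew-symmetric, this equals $J(g;u,v)$. \qed

\subsection{The phase shift}

We define
\[
\A^-=i\int_{-T_0}^0S(-t)m^{-1}fPS(t)\,dt,\qquad \A^+=-i\int_0^{T_0}S(-t)m^{-1}fPS(t)\,dt .
\]
For the probing waves $\tilde u^y,\tilde v^y$ and $|t|\le T_0$, Duhamel's formula gives
\begin{equation}\label{wA}
\|hw^-(t)-h\A^-u^y(t)\|_{L^2}+\|hw^+(t)-h\A^+v^y(t)\|_{L^2}\le C(|t|+h)h^{3/2}.
\end{equation}
Because rays may branch, $\A^\pm$ need not be pseudodifferential operators. But $\|h\A^\pm u\|\le C\|hPu\|$, and so they have symbols in a weak sense, which we now define.

Let $\LIM$ be the limit of the averages $\Lambda^{-1}\int_{e^{-2\Lambda}}^{e^{-\Lambda}}(\cdot)\,dh/h$ along a sequence $\Lambda\to\infty$. For a matrix symbol $b\in C_0^\infty$, the trace norm of $(2\pi h)^3\Op(b)$ is at most $C\|b\|_{L^1}+o(1)$. By weak compactness we can choose the sequence so that
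\begin{equation}\label{tau}
\LIM\,(2\pi h)^3\,{\rm Tr}\big(h\A^\pm\Op(b)\big)=\iint{\rm tr}(\tau^\pm b)\,dz\,d\xi
\end{equation}
for all such $b$. Here $\tau^\pm(z,\xi)$ are measurable matrices with $|\tau^\pm|\le C|\xi|$. The averages are invariant under dilations of $h$ in the limit, so $\tau^\pm$ are homogeneous of degree one in $\xi$.

Let $\varphi_z$ and $\varphi'_z$ be Schwartz functions that depend smoothly on $z$ and vanish for $z$ outside a compact set. The integral over $z$ of the rank one operators built from the corresponding wave packets is a pseudodifferential operator. Applying (\ref{tau}) to it gives
\begin{equation}\label{packet}
\LIM\int h^{-3}\Big\langle h\A^\pm\varphi_z\Big(\frac{\cdot-z}h\Big),\varphi_z'\Big(\frac{\cdot-z}h\Big)\Big\rangle dz
=\iint\tau^\pm\widehat\varphi_z\cdot\overline{\widehat\varphi_z'}\ \frac{d\xi\,dz}{(2\pi)^3}.
\end{equation}
The commutator $[hP,h\A^\pm]$ is $O(h)$ at bounded frequencies. Hence $\tau^\pm$ commutes with $m^{-1}\cC(\xi)$. For simple $\xi$ it therefore multiplies the amplitude of $\omega_j$ by a scalar $\tau_j^\pm(z,\xi)$, the {\em phase shift}.

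\begin{lemma}\label{lem transport}
On the set of $(z,\xi)$ with $z\in\Omega$ and $\xi$ simple, we have in the sense of distributions
\begin{equation}\label{transport}
\{\omega_j,\tau_j^-\}:=\p_\xi\omega_j\cdot\p_z\tau^-_j-\p_z\omega_j\cdot\p_\xi\tau^-_j=i\omega_j\,fE\cdot E .
\end{equation}
Moreover, let $z$ be near $\p\Omega$, and let $\eta$ be the inner normal at the nearest boundary point. Then, almost everywhere,
\begin{equation}\label{bdry}
|\tau_j^-(z,\xi)|\le C\,{\rm dist}(z,\p\Omega)\,|\xi|,\qquad\xi\in\Gamma_\eta .
\end{equation}
\end{lemma}

\pf For small $t$,
\[
S(-t)\A^-S(t)-\A^-=i\Big(\int_0^t-\int_{-T_0}^{t-T_0}\Big)S(-t')m^{-1}fPS(t')\,dt' .
\]
We test this as in (\ref{tau}) with $b\Pi_j$, where $b$ is scalar and supported at simple points over $\Omega$. The second integral does not contribute, by the last claim of Lemma \ref{lem probe}. Let $\Phi_t$ be the Hamilton flow of $\omega_j$. By Egorov's theorem for a simple eigenvalue \cite{BG}, the operator $S(t)\Op(b\Pi_j)S(-t)$ has principal symbol $(b\circ\Phi_{-t})\Pi_j$. Therefore
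\[
\tau_j^-\circ\Phi_t-\tau_j^-=i\int_0^t(\omega_jfE\cdot E)\circ\Phi_{t'}\,dt',
\]
which is (\ref{transport}).

For (\ref{bdry}), let $u$ and $u'$ be two waves of the form $u^z$, both with wave vectors in $\Gamma_\eta$. Then
\[
\langle m\A^-u(0),u'(0)\rangle=-\int_{-T_0}^0\langle f\p_tu,u'\rangle\,dt .
\]
Put $t_0=C\,{\rm dist}(z,\p\Omega)$. By Lemma \ref{lem sep}(a), the rays of $u'$ are outside $\oO$ at time $-t_0$ if $C$ is large. So $u'$ can be cut off to an outgoing field at that time, with error $O(h^\infty)$. Since $f\in\K_m$, the integral over $[-T_0,-t_0]$ is $O(h^\infty)$. The rest is at most $Ct_0h^{-1}\|u\|\,\|u'\|$. Now (\ref{bdry}) follows from (\ref{packet}). \qed

\subsection{Small scatterers}

We now apply Lemma \ref{lem var} with $g$ of the size of a wavelength. Below, $\eta$ runs over a countable dense set of unit vectors.

\begin{lemma}\label{lem const}
For almost every $z\in\Omega$ and $\zeta\in\R^3$, the function
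\[
\xi\mapsto\tau_j^-(z,\xi)+\overline{\tau_l^+(z,\xi+\zeta)}
\]
is, almost everywhere, locally constant on the part of the resonance surface where $\xi\in\Gamma_\eta$ and $\xi+\zeta\in\Gamma_{-\eta}$ are simple.
\end{lemma}

\pf Fix a real symmetric matrix $G$ and a real function $0\neq\gamma\in C_0^\infty(\R^3)$. Let $g_z=G\gamma((\cdot-z)/h)$, with $z$ in a compact subset of $\Omega$. For a probe, put
\[
J_{h,z}(y)=\psi(y)h^{-2}J(g_z;\tilde u^y,\tilde v^y).
\]
Let $\dot f_z$ correspond to $g_z$ in Lemma \ref{lem var}. It is bounded in $H^{-12}$ and independent of the probe. By (\ref{BI}),
\begin{equation}\label{BJ}
J_{h,z}=-hB_h\dot f_z+O(h^\infty).
\end{equation}

We first compute the limit of $J_{h,z}$. Let $b(z,\zeta)\in C_0^\infty$ be scalar, and let the probe be regular at all $z$ that occur in its support. Let $q^\tau$ be given by (\ref{q}) with the additional factor $\tau_j^-(z,\xi)+\overline{\tau_l^+(z,\xi')}$ in the integrand. It is locally integrable in $(z,\zeta)$ by Fubini's theorem. We claim that
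\begin{equation}\label{limJ}
\LIM\int\big(\Op(b)J_{h,z}\big)(z)\,dz=\iint b(z,\zeta)\widehat\gamma(\zeta)\,q^\tau(z,\zeta)G\ \frac{d\zeta\,dz}{(2\pi)^3}.
\end{equation}
Indeed, $(\Op(b)J_{h,z})(z)$ is the integral of $J_{h,z}(z+h\rho)$ against a Schwartz function of $\rho\in\R^3$. Put $t=hs$ in (\ref{J}). Then $J_{h,z}(z+h\rho)$ is the $s$-integral of
\[
h^{-3}\big(\langle g_z\,h\p_tu^y,\,hw^+\rangle-\langle hw^-,\,g_z\,h\p_tv^y\rangle\big),\qquad y=z+h\rho,
\]
up to $O(h^\infty)$. The fields $hw^\pm$ are $O(h^{3/2})$ in $L^2$. By (\ref{dec2}), the integrand is therefore bounded by $C_M(1+|\rho|)^M(1+|s|)^{-M}$, and we may pass to the limit for fixed $\rho$ and $s$.

For fixed $\rho$ and $s$, the fields $u^y$ and $v^y$ are wave packets at $z$ whose profiles tend to the frozen waves. By (\ref{wA}) and (\ref{packet}), in the limit $hw^-$ is replaced by $\tau^-(z,D)U$ and $hw^+$ by $\tau^+(z,D)V$. The Fourier computation that led to (\ref{q}) now gives (\ref{limJ}).

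Next we eliminate $\dot f_z$. Fix $(z_0,\zeta_0)$ with $z_0\in\Omega$ and $\zeta_0\ne0$, and take the probes of Lemma \ref{lem ell}. Near this point there are smooth $e_k$ with $\sum_ke_kq^k={\rm id}$. Let $B_h$ correspond to any other regular probe, and let $b$ be supported near $(z_0,\zeta_0)$. The parametrix construction gives
\[
\Op(b)B_h=\sum_k\Op(b_{k,h})B_h^k+O(h^\infty),\qquad b_{k,h}\to b\,q\,e_k .
\]
We apply this to $h\dot f_z$, and use (\ref{BJ}) and (\ref{limJ}). Since $b$ is arbitrary and $\widehat\gamma\neq0$ almost everywhere, we obtain for almost every $(z,\zeta)$ near $(z_0,\zeta_0)$
\[
q^\tau G=q\dot F,\qquad \dot F=\sum_ke_k\,(q^k)^\tau G .
\]
The matrix $\dot F=\dot F(z,\zeta,G)$ does not depend on the other probe. Let that probe run over a countable dense family. Comparing with (\ref{q}), we find that almost everywhere on the resonance surface
\[
\big(\tau_j^-(z,\xi)+\overline{\tau_l^+(z,\xi')}\big)\,GE\cdot E'=\dot FE\cdot E' ,
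\]
where $E$ and $E'$ are the electric parts of the amplitudes at $\xi$ and $\xi'$. By linearity this extends to complex $G$.

On a small connected piece of the surface, the functions $GE\cdot E'$ form a non-zero finite dimensional space of real analytic functions. We have shown that multiplication by $\tau_j^-+\overline{\tau_l^+}$ maps this space into itself. An eigenvector of this map is non-zero almost everywhere. Hence the multiplier equals the eigenvalue almost everywhere. \qed

\subsection{Collision invariants}

We need two facts on constant media.

\begin{lemma}\label{lem alg}
Let $m=(\epsilon,\mu)$ be constant.
\begin{enumerate}
\item[i.] On an open set where the multiplicity is constant, the values of $\bv_j$ do not lie in a plane.
\item[ii.] Let $m$ be birefringent. If $F_1,F_2$ are symmetric and $F_1E\cdot E+F_2H\cdot H=0$ for all amplitudes with simple $\xi$, then $(F_1,F_2)$ is a multiple of $(\epsilon,-\mu)$.
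\end{enumerate}
\end{lemma}

\pf i. Suppose that $n\cdot\bv_j=\lambda$ on an open set, with $n\ne0$. Take $\xi$ in this set, not parallel to $n$. Then $\omega_j(\xi)+\lambda t$ is an eigenvalue at $\xi+tn$ for small $t$. This is a polynomial identity in $t$, so it holds for all $t$. But the non-zero eigenvalues on this line have modulus at least $c(1+|t|)$. An affine function that is positive at $t=0$ either takes arbitrarily small positive values or is constant, so we have a contradiction.

ii. After a linear change of coordinates, $\mu=I$ and $\epsilon$ is diagonal. Let $\xi\perp e_3$; all but finitely many of these directions are simple. One amplitude has $E\parallel e_3$ and $H\parallel\xi\times e_3$. Since $\epsilon E\cdot E=|H|^2$, the form $F_2$ is scalar on the plane $e_3^\perp$. The same holds for the other coordinate planes, so $F_2$ is scalar. Subtracting a multiple of $(\epsilon,-\mu)$, we may assume that $F_2=0$.

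The other amplitude has $H\parallel e_3$, and $E\in e_3^\perp$ with $\epsilon E\perp\xi$. Hence $F_1$ vanishes on $e_3^\perp$, and likewise on the other coordinate planes. So $F_1=0$. \qed

\begin{lemma}\label{lem affine}
There are locally bounded measurable $X(z)\in\mathbb C^3$ and $\kappa(z)\in\mathbb C$ on $\Omega$ such that
\[
\tau_j^-(z,\xi)=X(z)\cdot\xi+\kappa(z)\,\omega_j(z,\xi),\qquad j=1,2 .
\]
\end{lemma}

\pf Fix $z$ outside a null set. Let $\Sigma$ be the set of simple $\xi\in\Gamma_\eta$ with $\omega_j=1$, and $\Sigma'$ the set of simple $\xi'\in\Gamma_{-\eta}$ with $\omega_l=1$. Write $\bv=\bv_j(\xi)$ and $\bv'=\bv_l(\xi')$; these are never equal. The gradients
\[
A=\nabla_\xi\tau_j^-,\qquad A'=-\nabla_{\xi'}\overline{\tau_l^+}
\]
are homogeneous of degree zero, so they define distributions on $\Sigma$ and $\Sigma'$. The tangent plane of a resonance surface is orthogonal to $\bv-\bv'$. Lemma \ref{lem const} therefore gives
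\begin{equation}\label{cross}
(A-A')\times(\bv-\bv')=0\qquad\hbox{on }\Sigma\times\Sigma' .
\end{equation}

Integrate (\ref{cross}) in $\xi'$ against a bump function of integral one. This shows that $A\times(\bv-\bar\bv')$ is smooth, where $\bar\bv'$ is the average of $\bv'$. By Lemma \ref{lem alg}, near any $\xi$ we can choose two bumps that give independent vectors $\bv-\bar\bv'$. So $A$ is smooth, and by symmetry so is $A'$. Thus $A-A'=\kappa(\xi,\xi')(\bv-\bv')$ with a continuous $\kappa$.

Take $\xi_1',\xi_2'$ with $\bv_1'\neq\bv_2'$. For every $\xi$,
\[
A_2'-A_1'=\kappa(\xi,\xi_1')(\bv-\bv_1')-\kappa(\xi,\xi_2')(\bv-\bv_2').
\]
So $A_2'-A_1'$ lies in the span of $\bv-\bv'_1$ and $\bv_2'-\bv_1'$. Since $\bv$ does not stay in a plane, $A_2'-A_1'=\kappa_0(\bv_2'-\bv_1')$ for some $\kappa_0$. It follows that $\kappa(\xi,\xi_1')=\kappa(\xi,\xi_2')=\kappa_0$ whenever $\bv$ is off the line through $\bv_1'$ and $\bv_2'$, which is the case for a dense set of $\xi$. Hence $\kappa$ is constant, and
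\[
A-\kappa\bv=A'-\kappa\bv'=X
\]
with a constant vector $X$. Euler's identity gives the claimed formula in $\Gamma_\eta$.

The pair $(X,\kappa)$ is determined by $A'$, so it is the same for $j=1$ and $j=2$. It is also determined by $\tau_j^-$ on any open set of $\xi$, so it is the same for overlapping cones. Finally, $X$ and $\kappa$ can be written locally as integrals of $\tau_j^-$ against smooth functions, so they are measurable and locally bounded. \qed

We can now finish the proof of Theorem \ref{thm gen}. A diffeomorphism $\Psi$ acts on each of the two tensors by
\[
\Psi^*\epsilon=(\det D\Psi)\,(D\Psi)^{-1}(\epsilon\circ\Psi)(D\Psi)^{-T}.
\]
Let ${\mathcal L}_X$ be the corresponding Lie derivative. The eigenvalues of $\Psi^*m$ are $\omega_j(\Psi(z),(D\Psi)^{-T}\xi)$, and a variation $\dot m$ changes $\omega_j$ by $-\omega_j\,\dot mp\cdot p$. Therefore $\{\omega_j,X\cdot\xi\}=\omega_j({\mathcal L}_Xm)p\cdot p$. Inserting Lemma \ref{lem affine} into (\ref{transport}), we get
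\[
({\mathcal L}_X\epsilon-if)E\cdot E+({\mathcal L}_X\mu)H\cdot H+2(E\times H)\cdot\nabla\kappa=0
\]
in the sense of distributions.

Replacing $\xi$ by $-\xi$ replaces $(E,H)$ by $(E,-H)$. So the last term vanishes by itself, and $\kappa$ is constant. Locally in $z$, finitely many values of $\xi$ suffice in Lemma \ref{lem alg}(ii). Hence there is a scalar distribution $b$ such that
\begin{equation}\label{killing}
{\mathcal L}_X\epsilon-if=b\,\epsilon,\qquad{\mathcal L}_X\mu=-b\,\mu\qquad\hbox{in }\Omega .
\end{equation}

The second equation says that $X$ is a conformal Killing field of the metric $\mu^{-1}$. In dimension three such a field is smooth, and its 2-jet solves a linear differential equation along every curve. In particular, $X$ extends smoothly to $\oO$.

By (\ref{bdry}), at each boundary point $X\cdot\xi+\kappa\omega_j=0$ on an open cone. By Lemma \ref{lem alg}(i), this forces $X=0$ on $\p\Omega$. A conformal Killing field that vanishes on a hypersurface vanishes identically. So $X=0$, and (\ref{killing}) gives $b=0$ and $f=0$. This proves Theorem \ref{thm gen}. \qed

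\subsection{Determination of both tensors}

We use the following case of the theorem announced in \cite{OAI}. Two smooth metrics on a compact connected 3-manifold with boundary, which have the same Dirichlet-to-Neumann energy form, are related by a diffeomorphism fixing the boundary.

\begin{corollary}\label{cor both}
Let $\oO$ be diffeomorphic to a closed ball, and let $m_0$ belong to the open dense set of Theorem \ref{thm gen}. Suppose that $m_1$ and $m_2$ are sufficiently close to $m_0$ and have the same admittance map on every time interval. Then $\Psi^*m_2=m_1$ in $\Omega$ for a diffeomorphism $\Psi$ of $\oO$ fixing $\p\Omega$.
\end{corollary}

\pf We first pass to the static limit, following the idea of \cite{La}. After a Laplace transform in time, the data determine, for each $s>0$ and each tangential field $\varphi$, the number
\[
\min_{\nu\times E=\varphi}\int_\Omega\big(\mu^{-1}{\rm curl}\,E\cdot{\rm curl}\,E+s^2\epsilon E\cdot E\big)dx .
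\]
Since $\Omega$ is a ball, the limit as $s\to0$ is the minimum of $\int\mu^{-1}B\cdot B$ over divergence free fields $B$ with the normal flux determined by $\varphi$. Every flux of mean zero occurs. This is the Neumann-to-Dirichlet form of ${\rm div}\,\mu\nabla$, that is, of the metric $(\det\mu)\mu^{-1}$. By \cite{OAI}, $\Psi^*\mu_2=\mu_1$ for some $\Psi$ fixing the boundary.

As $m_1,m_2\to m_0$, these isometries are precompact in $C^\infty$. Any limit is an isometry fixing the boundary, hence the identity. So $\Psi^*m_2$ has an extension to $\R^3$ close to $m_0$. It has the same permeability and the same admittance map as $m_1$ in $\Omega$. Theorem \ref{thm stab} with $\pi=0$ completes the proof. \qed

\subsection{Outlook}

1. We do not know whether $\K_m=\{0\}$ for every medium satisfying the ray condition. Nor do we compare media that are far from each other.

2. Corollary \ref{cor both} contains no stability estimate for $\mu$. When both tensors vary, the variations $(b\epsilon,-b\mu)$ in Lemma \ref{lem alg} leave the speeds unchanged. They would have to be detected at a lower order than the phase shift used here.

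\section*{Appendix: Propagation along rays}

We prove Proposition \ref{prop prop}, say for $t\ge0$. We conjugate by $m_n^{1/2}$, so that $h_nP_n$ is self-adjoint in $L^2(dx)$ with principal symbol $a_n\to a$. We drop the index $n$ from $h$ and $P$, and denote the wave by $u$.

Let $b$ be a compactly supported symbol and $\chi_1\in C_0^\infty(\R)$. By the Helffer--Sj\"ostrand formula \cite[Ch.~8]{DS}, $\chi_1(hP)\Op(b)$ is a pseudodifferential operator with principal symbol $\chi_1(a_n)b$, microsupported in ${\rm supp}\,b$. Only a parametrix of $hP-\lambda$ on ${\rm supp}\,b$ is needed for this, so the kernel of $P$ does no harm. In particular, $u(0)$ is microsupported in $K_0=\{y\}\times{\rm supp}\,\widehat\phi$.

Fix a small $\e>0$. By a partition of unity we may assume that $\chi$ is supported within $\e/2$ of a number $\omega$. For a point $Z$ of phase space, consider the vectors
\[
\big(\p_\xi a(Z')e\cdot\bar e,\ -\p_xa(Z')e\cdot\bar e\big),\qquad |Z'-Z|\le\e,
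\]
where $e$ is a unit vector in the spectral subspace of $a(Z')$ for $[\omega-\e,\omega+\e]$. Let ${\mathcal V}_\e(Z)$ be the closed $\e$-neighborhood of their convex hull.

Let $R$ consist of the closed $\e$-neighborhood of $\{0\}\times K_0$ in time and phase space, and of all points reached from it by forward solutions of $\dot Z\in{\mathcal V}_{3\e}(Z)$. On bounded time intervals $R$ is compact. As $\e\to0$, these solutions converge along subsequences to rays. Hence, for small $\e$ and uniformly in $\omega$, the set $R$ contains no point over a neighborhood of $(t,x)$.

If $W\in{\mathcal V}_{2\e}(Z_0)$ and $|Z-Z_0|<\e$, then $W\in{\mathcal V}_{3\e}(Z)$. So $(\p_t+W\cdot\nabla)1_R\ge0$ for $|Z-Z_0|<\e$. Mollifying $1_R$ on a scale much smaller than $\e$, we get a smooth function $\varrho$ such that
\[
(\p_t+W\cdot\nabla)\varrho(t',Z)\ge0\qquad\hbox{for }W\in{\mathcal V}_{2\e}(Z).
\]
Moreover $\varrho=1$ near $\{0\}\times K_0$, and $\varrho=0$ over a neighborhood of $(t,x)$.

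Choose a real $\chi_1$, supported within $\e$ of $\omega$, with $\chi_1=1$ on ${\rm supp}\,\chi$. Then $u=\chi_1(hP)u$. For large $n$ we have the matrix inequality
\[
N:=\chi_1(a_n)\big(\p_t\varrho+\{a_n,\varrho\}\big)\chi_1(a_n)\ge0 .
\]

Let $\beta_0,\beta_1,\dots$ be smooth, non-negative and non-increasing functions, equal to one near $0$ and to zero near $1$, with $\beta_{k+1}=1$ near ${\rm supp}\,\beta_k$. Put $Q_k=\Op(\beta_k(\varrho))$. These symbols are scalar and constant outside a compact set. Therefore
\[
\frac d{dt}\|Q_ku\|^2\le2\,{\rm Re}\big\langle\Op\big(\beta_k(\varrho)\beta_k'(\varrho)N\big)u,u\big\rangle+Ch\|Q_{k+1}u\|^2+O(h^\infty).
\]
The symbol in the first term is non-positive. By the sharp G\aa rding inequality for systems, this term is also at most $Ch\|Q_{k+1}u\|^2+O(h^\infty)$. Since $Q_ku(0)=O(h^\infty)$, iteration in $k$ gives $Q_0u=O(h^\infty)$ on bounded time intervals.

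The symbol of $Q_0$ equals one over a neighborhood of $(t,x)$. Hence $u(t_n)=O(h^\infty)$ in $L^2$ near $x$. The derivatives of $u$ are bounded by powers of $h^{-1}$, so interpolation completes the proof. \qed

\end{document}
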